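\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\sL}{\mathscr L}
\newcommand{\sT}{\mathsf T}
\newcommand{\rR}{\mathrm R}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\SO}{SO}

\title{Large values of cusp forms at special points\\ of locally symmetric spaces}
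\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Hecke--Maass cusp forms on a congruence locally symmetric space, compact or not and of arbitrary level, reach a fixed power of their eigenvalue at every point whose rational stabilizer is large in a precise sense. Such points are dense when the group is not split at infinity and has a rational Cartan involution. This extends a theorem of Brumley and Marshall to non-compact quotients and makes its exponent effective. We also show that rational Cartan involutions always exist in types $B$, $C$, $E_7$, $E_8$, $F_4$ and $G_2$, which answers a question of theirs for these types.
\end{abstract}

\renewcommand{\abstractname}{Résumé}
\begin{abstract}
Sur un espace localement symétrique de congruence, compact ou non et de niveau quelconque, les formes cuspidales de Hecke--Maass atteignent une puissance fixe de leur valeur propre en tout point dont le stabilisateur rationnel est assez grand. L'exposant est effectif. On montre aussi l'existence d'involutions de Cartan rationnelles pour les types $B$, $C$, $E_7$, $E_8$, $F_4$ et $G_2$.
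\end{abstract}

\section*{Introduction}

\subsection{The context}

This article concerns questions left open by Brumley and Marshall \cite{BM1} on the size of Maass forms.

We first recall the problem. Iwaniec and Sarnak \cite{IS} conjectured that on a fixed compact part of an arithmetic hyperbolic surface, an $L^2$-normalized eigenfunction with eigenvalue $\lambda$ is $O(\lambda^\varepsilon)$. Rudnick and Sarnak \cite{RS} showed that the analogue fails in dimension three. They found a weighted sum of point values which vanishes on all forms outside a sparse family of theta lifts. The mean square of this sum over the whole spectrum is known, so it must be large on the sparse family. Further hyperbolic examples were given by Donnelly \cite{Do} and Milićević \cite{Mi}.

The general result is that of \cite{BM1}. Let $G$ be an \emph{anisotropic} semisimple group over a totally real field $F$, compact at all real places but one, where it is non-compact, almost simple and not split. Assume that some $F$-involution of $G$ induces a Cartan involution at that place. Then the congruence quotients of $G$, which are compact, carry eigenfunctions whose sup norms grow like a power of the eigenvalue. Explicit exponents for compact quotients of orthogonal groups were later found in \cite{BM2}. Three points are left open in \cite[\S\S1.1--1.4]{BM1}.

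The first is the non-compact case. Cusp forms can have large peaks which move out to infinity with the eigenvalue \cite{BT}, but this says nothing about a fixed compact set. The only non-compact examples recorded in \cite{BM1} are those of Lapid and Offen \cite{LO} for $\mathrm{SL}_m(\C)$, which depend on conjectural bounds for $L$-values. Brumley and Marshall suggest that quotients of suitable level could be reached with a simple trace formula.

The second is that their exponent is logically ineffective, since it comes from model-theoretic bounds for $p$-adic orbital integrals.

The third is whether a rational Cartan involution exists automatically. They expect a negative answer in types $A$, $D$ and $E_6$ and leave the other types undecided.

\subsection{Our results}

Let $G$ be a connected, $\Q$-almost simple semisimple group over $\Q$ with $G(\R)$ non-compact, and let $S$ be its symmetric space. For a compact open subgroup $K_f\subset G(\A_f)$ put
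\[
Y=G(\Q)\backslash \bigl(S\times G(\A_f)/K_f\bigr).
\]
Let $\cB$ be any orthonormal basis of $L^2_{\mathrm{cusp}}(Y)$ made of joint eigenfunctions of the invariant differential operators and of the Hecke algebras outside a fixed finite set of primes. If $G$ is anisotropic, every function counts as cuspidal. For $x\in S$ we write $\phi(x)=\phi(x,1)$.

Each $\phi\in\cB$ has a spectral parameter $\nu_\phi\in\fa_\C^*/W$, normalized so that real parameters are tempered. For $\nu\in\fa^*$ let $\cB(\nu,Q)$ be the set of $\phi\in\cB$ with $\nu_\phi$ within distance $Q$ of $W\nu$. Its expected size is measured by
\[
\beta(\nu)=\prod_{\alpha>0}(1+|\langle\alpha,\nu\rangle|)^{m_\alpha},
\]
where $\alpha$ runs over the positive restricted roots of $G(\R)$ and $m_\alpha$ is the multiplicity. Fix $0<c\le1$. We call $\nu$ \emph{balanced} if its component on each irreducible factor of $S$ has norm at least $c|\nu|$. This is no condition when $S$ is irreducible, and $\nu$ may be singular.

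For $x\in S$ let $H_x$ be the Zariski closure of the stabilizer of $x$ in $G(\Q)$. We call $x$ \emph{special} if
\begin{equation}\label{eq:special}
B\cap H_{x,\C}\ \text{ contains a non-trivial torus, for every Borel subgroup } B\subset G_\C .
\end{equation}
The set of special points is stable under $G(\Q)$, so it is empty or dense. The group $H_x(\R)$ is compact, and the period
\[
\cP_x(\phi)=\int_{H_x(\Q)\backslash H_x(\A_f)}\phi(x,h)\,dh
\]
is a finite weighted sum of values of $\phi$. Put $\cB_x(\nu,Q)=\{\phi\in\cB(\nu,Q):\cP_x(\phi)\ne0\}$. We prove two estimates for this family.

\begin{theo}[cf.\ Theorems \ref{thm:mean} and \ref{thm:count}]\label{thm:two}
Let $x\in S$, and let $\nu$ be balanced with $|\nu|$ large.
\begin{enumerate}
\item There is $Q>0$, independent of $\nu$, such that $\sum_{\phi\in\cB_x(\nu,Q)}|\phi(x)|^2\gg\beta(\nu)$.
\item If $x$ is special, there is $\delta>0$ such that $\#\cB_x(\nu,Q)\ll_Q\beta(\nu)|\nu|^{-2\delta}$ for every $Q$.
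\end{enumerate}
\end{theo}

The comparison of a mean square with a count is the argument of \cite{RS}. The idea of running it for symmetric subgroups through the Satake parameters of distinguished representations was suggested by Lapid, on the basis of a theorem of Sakellaridis, and is discussed in \cite{BM1}. For the first estimate we use a relative trace formula whose test function has cuspidal image. It is obtained by adapting the construction of Lindenstrauss and Venkatesh \cite{LV} to non-split groups, and it puts no condition on the level. For the second estimate we cut $Y$ at a height which is a small power of $|\nu|$. Above the cut we use a packing argument. Below it we use an amplifier detecting a subvariety of Satake parameters, as Finis and Lapid \cite{FL} do for the non-cuspidal spectrum. Neither Eisenstein series nor orbital integrals have to be estimated.

The two estimates together give our main theorem.

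\begin{theo}\label{thm:main}
Let $x\in S$ be special. There are $\delta,Q>0$ such that for every balanced $\nu$ with $|\nu|$ large, some cusp form $\phi\in\cB(\nu,Q)$ satisfies
\[
|\phi(x)|\gg|\nu|^{\delta}.
\]
The exponent $\delta$ is effectively computable from the complex pair $(G_\C,H_{x,\C})$.
\end{theo}

The existence of special points is studied in the appendix, where we prove the following.

\begin{theo}[cf.\ \S\ref{par:cartan}]\label{thm:cartan}
Let $G'$ be an absolutely almost simple group of type $B$, $C$, $E_7$, $E_8$, $F_4$ or $G_2$ over a number field $F$, and let $v$ be a real place of $F$. Then some $F$-automorphism of $G'$ induces a Cartan involution of $G'(F_v)$.
\end{theo}

\begin{cor}[cf.\ \S\ref{par:examples}]\label{cor:main}
In each of the following cases the conclusion of Theorem \ref{thm:main} holds for every $K_f$, at a dense set of points $x$.
\begin{enumerate}
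\item Some $\Q$-involution of $G$ induces a Cartan involution on each non-compact simple factor of $G(\R)$, and one of these factors is not split.
\item The isometry algebra of $S$ is $\mathfrak{so}(p,q)$ with $p-q\ge3$ odd, $\mathfrak{sp}(p,q)$, $\mathfrak f_{4(-20)}$, $\mathfrak e_{7(-5)}$, $\mathfrak e_{7(-25)}$ or $\mathfrak e_{8(-24)}$.
\item $S$ is real hyperbolic of dimension at least $4$, and $G$ is not of triality type.
\end{enumerate}
\end{cor}

The first case contains \cite[Theorem 1.1]{BM1}. It also contains $\mathrm{SL}_m$ over any CM field for $m\ge2$, with the involution $g\mapsto{}^t\bar g^{-1}$. The last two cases assume no rational involution, so they go beyond \cite{BM1} for compact quotients as well. Our exponent is small, and we do not expect it to be sharp. The level is fixed throughout.

\section{Prolegomena}

\subsection{Notation}

Put $n=\dim G$ and $[G]=G(\Q)\backslash G(\A)$. Fix $x\in S$, let $K_\infty$ be its stabilizer in $G(\R)$, and put $K=K_\infty K_f$. Then $Y=[G]/K$ and $\phi(x)$ is the value of $\phi$ at $1$. We write $H=H_x$ and $\cP=\cP_x$. Since $K_\infty$ is a real algebraic group, we have
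\begin{equation}\label{eq:H}
H(\R)\subset K_\infty,\qquad H(\Q)=G(\Q)\cap K_\infty .
\end{equation}
Thus $H$ is reductive, possibly disconnected, and $H(\Q)$ is a cocompact lattice in $H(\A_f)$.

Let $\fg_\R=\mathfrak k\oplus\fp=\mathfrak n\oplus\fa\oplus\mathfrak k$ be the Cartan and Iwasawa decompositions at $x$. The Killing form gives the norms on $\fa$ and $\fa^*$ and the distance $d$ on $S$. For spectral parameters, $|\mu-\nu|$ is the distance between $W$-orbits. We have $|\mathrm{Im}\,\nu_\phi|\le|\rho|$ for $\phi\in\cB$. We fix a basis of $\fg(\Q)$, so that $\Ad(g)$ is a matrix.

We put $T=|\nu|$. Implied constants may depend on $G$, $K_f$, $x$, $c$, $Q$ and the finite set of excluded primes, but not on $\nu$.

\subsection{The Siegel domain}

Let $A_0$ be a maximal $\Q$-split torus of $G$ and $\Delta_0$ a set of simple roots. Put
\[
A^+=\{a\in A_0(\R)^\circ:\alpha(a)\ge1\ \text{for all}\ \alpha\in\Delta_0\},\qquad |a|=\max_{\alpha\in\Delta_0}\alpha(a),
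\]
with $|1|=1$ if $G$ is anisotropic. By reduction theory there is a compact set $\Omega=\Omega K\subset G(\A)$ with $G(\A)=G(\Q)A^+\Omega$. We denote by $Y(R_1,R_2)$ the image in $Y$ of
\[
\{a\omega: a\in A^+,\ R_1\le|a|\le R_2,\ \omega\in\Omega\}.
\]

\subsection{Spherical functions}

The spherical transform $f\mapsto\hat f$ identifies $\cH_\infty=C_c^\infty(K_\infty\backslash G(\R)/K_\infty)$ with the algebra of $W$-invariant Paley--Wiener functions on $\fa^*_\C$. Its inverse is
\[
f(g)=\int_{\fa^*}\hat f(\mu)\,\varphi_{-\mu}(g)\,b(\mu)\,d\mu ,
\]
where $\varphi_\mu$ is the spherical function \cite[Ch.~IV]{He}. By the Gindikin--Karpelevich formula, the Plancherel density satisfies $b(\mu)\ll\beta(\mu)$, and $b(\mu)\gg_\eta\beta(\mu)$ at distance at least $\eta>0$ from the walls. Note that
\begin{equation}\label{eq:beta}
\beta(\mu)\ll\beta(\nu)(1+|\mu-\nu|)^n .
\end{equation}

We call a family $(f_\nu)_{\nu\in\fa^*}$ in $\cH_\infty$ \emph{localized} if the supports lie in a fixed compact set and $\hat f_\nu(\mu)\ll_N(1+|\mu-\nu|)^{-N}$ for all $N$ and all $\mu\in\fa^*$. This property is preserved by convolution, by $f\mapsto f^*$ where $f^*(g)=\overline{f(g^{-1})}$, and by multiplication of $\hat f_\nu$ by a fixed $W$-invariant trigonometric polynomial.

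\begin{lem}\label{lem:decay}
A localized family satisfies $f_\nu(g)\ll\beta(\nu)$. If $\nu$ is balanced, then
\[
f_\nu(g)\ll\beta(\nu)\bigl(1+T\,d(x,gx)\bigr)^{-1/2}.
\]
\end{lem}

\begin{proof}
The first bound follows from inversion and \eqref{eq:beta}. For the second, the range $|\mu-\nu|>cT/2$ contributes $O(\beta(\nu)(1+T)^{-1})$, which is admissible because $g$ stays in a compact set. In the remaining range each component $\mu_j$ of $\mu$ has norm at least $cT/2$. We conclude by the bound of Blomer and Pohl \cite[Theorem 2]{BP}: for $X$ in a bounded subset of $\fa$,
\[
\varphi_\mu(\exp X)\ll\prod_j(1+|\mu_j||X_j|)^{-1/2},
\]
the product being over the simple factors.
\end{proof}

\begin{lem}\label{lem:k}
For each $Q>0$ there is a localized family $k_\nu$ with the following properties on the tube $|\mathrm{Im}\,\mu|\le|\rho|$: we have $\hat k_\nu(\mu)\ll_N(1+|\mu-\nu|)^{-N}$ for all $N$, and $|\hat k_\nu(\mu)|\ge1$ when $|\mu-\nu|\le Q$.
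\end{lem}

\begin{proof}
Take a Paley--Wiener function $u$ with $u\ge0$ on $\fa^*$ and $u(0)=2$, and put $\hat k_\nu(\mu)=\sum_{w\in W}u(\epsilon(w\mu-\nu))$. On the tube, replacing $\mu$ by its real part changes the sum by $O(\epsilon)$. Hence $\mathrm{Re}\,\hat k_\nu(\mu)\ge2-O(\epsilon(1+Q))$ when $|\mu-\nu|\le Q$. It suffices to fix $\epsilon$ small.
\end{proof}

\subsection{Hecke algebras}\label{par:hecke}

For almost all $p$, the group $G$ has a reductive model over $\Z_p$ whose Lie algebra is spanned by our basis, we have $K_f=K_pK^p$ with $K_p=G(\Z_p)$, and $\cB$ consists of eigenfunctions of $\cH_p=C_c(K_p\backslash G(\Q_p)/K_p)$. Let $\sL$ be the set of such primes at which $G$ is split. It has positive density by Chebotarev's theorem. We give $K_p$ and $K_f$ volume one, and extend elements of $\cH_p$ to $G(\A_f)$ by $1_{K^p}$.

Let $X_*$ be the cocharacter lattice of the absolute root datum of $G$ and $W_0$ its Weyl group. For $p\in\sL$ the Satake transform $h\mapsto\hat h$ identifies $\cH_p$ with the algebra $\C[X_*]^{W_0}$ of invariant Laurent polynomials in $s\in\mathrm{Hom}(X_*,\C^\times)$. We write $s_p(\phi)$ for the parameter of $\phi$. We shall use two standard facts \cite{Ma}.
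\begin{enumerate}
\item[H1)] The Satake transform is triangular for the dominance order. So if $\hat h$ lies in a fixed finite-dimensional space, then $p^\kappa\Ad(g)$ is integral on the support of $h$, with $\kappa$ independent of $p$.
\item[H2)] The Plancherel measure is the probability measure on the compact torus proportional to $\prod_\alpha(1-s(\alpha^\vee))(1-p^{-1}s(\alpha^\vee))^{-1}ds$. It is therefore bounded above and below by constant multiples of $\prod_\alpha(1-s(\alpha^\vee))\,ds$, uniformly in $p$.
\end{enumerate}

\subsection{Automorphic kernels}

Let $f$ belong to the tensor product of $\cH_\infty$ with finitely many $\cH_p$, $p\in\sL$. The convolution operator $\rR(f)$ has kernel
\[
\mathrm K_f(y_1,y_2)=\sum_{\gamma\in G(\Q)}f(y_1^{-1}\gamma y_2)
\]
and acts on $\phi\in\cB$ by a scalar $\hat f(\phi)$. The function $\mathrm K_f(\cdot,y)$ has compact support in $Y$, and
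\begin{equation}\label{eq:coeff}
\langle \mathrm K_f(\cdot,y),\phi\rangle=\hat f(\phi)\overline{\phi(y)},\qquad
\langle \mathrm K_f(\cdot,y_2),\mathrm K_f(\cdot,y_1)\rangle=\mathrm K_{f^**f}(y_1,y_2).
\end{equation}
Bessel's inequality gives
\begin{equation}\label{eq:bessel}
\sum_{\phi\in\cB}|\hat f(\phi)|^2|\phi(y)|^2\le \mathrm K_{f^**f}(y,y).
\end{equation}

\subsection{Some bounds}

Applying \eqref{eq:bessel} to the function $k_\mu$ of Lemma \ref{lem:k}, we obtain
\begin{equation}\label{eq:local}
\sum_{\phi\in\cB(\mu,Q)}|\phi(x)|^2\ll_Q\beta(\mu)\qquad(\mu\in\fa^*).
\end{equation}

\begin{lem}\label{lem:high}
There is $C_0>0$ such that for $T$ large, every $\phi\in\cB(\nu,Q)$ satisfies
\[
\int_{Y(1,T^{C_0})}|\phi|^2\ge\tfrac12 .
\]
\end{lem}

\begin{proof}
We may assume that $G$ is isotropic. We use the rapid decay of cusp forms in the following form: there are $D_1,\dots,D_l$ in the enveloping algebra, independent of $\phi$, such that
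\[
|\phi(a\omega)|\le|a|^{-1}\sum_i\|D_i\phi\|_2\qquad(a\in A^+,\ \omega\in\Omega).
\]
Indeed, Sobolev's inequality bounds each derivative of $\phi$ at $a\omega$ by a Sobolev norm times one fixed power of $|a|$. Then \cite[Lemma I.2.10]{MW}, applied to the maximal parabolic subgroup attached to a root $\alpha$ with $\alpha(a)=|a|$, gains any prescribed power of $|a|$.

As $\phi$ is $K_\infty$-invariant, the Laplacian of the group $G(\R)$ acts on it by a scalar which is $O(T^2)$. Hence the norms $\|D_i\phi\|_2$ are bounded by a power of $T$ \cite[\S6]{Ne}. The lemma follows because $Y$ has finite volume.
\end{proof}

\section{Operators with cuspidal image}\label{sec:cusp}

In this section and the next we fix one prime $p\in\sL$. The method is that of \cite{LV}.

\subsection{The multiplier}

Let $P$ be a proper parabolic $\Q$-subgroup of $G$, with unipotent radical $N$ and Levi quotient $M$. Put $\Q'=\R\times\Q_p$. The image of $P(\Q')\cap K_\infty K_p$ in $M(\Q')$ is a maximal compact subgroup, hyperspecial at $p$. Let $\cH^M$ be the corresponding algebra of smooth, compactly supported, bi-invariant functions. The spherical transform identifies $\cH^M$ with the functions of $(\mu,s)$ which are Paley--Wiener in $\mu$, Laurent polynomial in $s$, and invariant under the two Weyl groups of $M$. For $f\in\cH_\infty\otimes\cH_p$, the constant term
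\[
f^P(m)=\delta_P^{1/2}(m)\int_{N(\Q')}f(mu)\,du
\]
lies in $\cH^M$ and has the same transform as $f$.

Choose a non-trivial $\Q$-cocharacter $\lambda$ of the centre of $M$. Let $\A'$ be the ring of adeles away from $\infty$ and $p$. The set $N(\A')\backslash G(\A')/K^p$ is a finite union of $M(\A')$-orbits with open stabilizers. So the compact central subgroup $\lambda(\prod_{\ell\ne p}\Z_\ell^\times)$ acts on it through a finite quotient. Choose $j\ge1$ such that the component of $\lambda(p^j)$ in $M(\A')$ acts trivially, and let $z_P$ be the component of $\lambda(p^j)$ in $M(\Q')$.

The translation $f_1\mapsto f_1(z_P^{-1}\,\cdot)$ of $\cH^M$ multiplies transforms by $e^{i\mu(X_P)}s(\xi_P)$, for some $X_P\in\fa\smallsetminus\{0\}$ and $\xi_P\in X_*$. Both are fixed by the respective Weyl groups of $M$. Letting $P$ run over representatives of the finitely many conjugacy classes, we define
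\[
\Psi(\mu,s)=\prod_P\ \prod_{X\in WX_P}\ \prod_{\xi\in W_0\xi_P}\bigl(1-e^{i\mu(X)}s(\xi)\bigr).
\]
The product is empty if $G$ is anisotropic. The function $\Psi$ is invariant under $W\times W_0$. Hence for $k\in\cH_\infty$ there is a unique $k^\Psi\in\cH_\infty\otimes\cH_p$ with transform $\Psi(\mu,s)\hat k(\mu)$.

\begin{prop}\label{prop:cuspidal}
For $f=k^\Psi$ and $y\in G(\A)$, the function $\mathrm K_f(\cdot,y)$ is cuspidal.
\end{prop}

\begin{proof}
It is enough to show that the constant term $(\rR(f)\psi)_P$ vanishes for every $\psi\in C_c^\infty(Y)$ and each of our representatives $P$. Fix $g'\in G(\A')$ and put $\psi'(m)=\delta_P^{-1/2}(m)\psi_P(mg')$ for $m\in M(\Q')$. The function $\psi_P$ is left invariant under $\lambda(p^j)\in M(\Q)$, and $\delta_P(z_P)=1$ by the product formula. By the choice of $j$, it follows that $\psi'$ is invariant under $z_P$.

The transform of $f$ is divisible by $1-e^{i\mu(X_P)}s(\xi_P)$, and the quotient is invariant under the Weyl groups of $M$. So $f^P=f_1-f_1(z_P^{-1}\,\cdot)$ for some $f_1\in\cH^M$. The Iwasawa decomposition gives
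\begin{align*}
\delta_P^{-1/2}(m)(\rR(f)\psi)_P(mg')&=\int_{M(\Q')}\psi'(mm')f^P(m')\,dm'\\
&=\int_{M(\Q')}\bigl(\psi'(mm')-\psi'(z_Pmm')\bigr)f_1(m')\,dm'=0 .
\end{align*}
The points $mg'$ represent all of $N(\A)\backslash G(\A)/K$, so the constant term vanishes.
\end{proof}

\subsection{A lower bound for the multiplier}

\begin{lem}\label{lem:Psi}
Let $B_\nu$ be the unit ball about $\nu$ in $\fa^*$. Uniformly for $\nu\in\fa^*$ and for $s$ in a compact subset of $\mathrm{Hom}(X_*,\C^\times)$, we have
\[
\int_{B_\nu}|\Psi(\mu,s)|^2\,b(\mu)\,d\mu\gg\beta(\nu).
\]
\end{lem}

\begin{proof}
Expand $\Psi(\mu,s)=\sum_Xc_X(s)e^{i\mu(X)}$, with $X$ in a fixed finite set. Choose a linear form on $\fa$ which vanishes at no point of the orbits $WX_P$. The frequency maximizing it arises from a single term of the expanded product. Its coefficient is therefore, up to sign, a monomial in $s$, and is bounded away from zero.

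Translation by $\nu$ does not change the absolute values of the coefficients. Since norms on a finite-dimensional space are equivalent, $\int_{B_\nu}|\Psi|^2d\mu\gg1$. As $\Psi$ is bounded, this remains true after removing the $\eta$-neighbourhood of the walls, for a small fixed $\eta$. On what is left of $B_\nu$ we have $b(\mu)\gg\beta(\mu)\gg\beta(\nu)$.
\end{proof}

\section{The relative trace formula}

Take $k_\nu$ from Lemma \ref{lem:k} with $Q=1$, and put $f_\nu=k_\nu^\Psi$ and $F_\nu=f_\nu^**f_\nu$. Then $F_\nu$ is a finite sum of tensor products of a localized family with a fixed element of $\cH_p$. In particular Lemma \ref{lem:decay} applies to it.

\subsection{The spectral side}

By Proposition \ref{prop:cuspidal}, Parseval's identity for $\cB$ applies to $\mathrm K_{f_\nu}(\cdot,y)$. The period being a finite sum, \eqref{eq:coeff} gives
\begin{equation}\label{eq:rtf}
J(\nu):=\int_{H(\Q)\backslash H(\A_f)}\mathrm K_{F_\nu}(1,h)\,dh
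=\sum_{\phi\in\cB}|\hat f_\nu(\phi)|^2\,\phi(x)\,\overline{\cP(\phi)} .
\end{equation}

\subsection{The geometric side}

\begin{prop}\label{prop:geom}
For balanced $\nu$ with $T$ large, we have $|J(\nu)|\gg\beta(\nu)$.
\end{prop}

\begin{proof}
Let $h$ run over a relatively compact fundamental domain. The supports of the $F_\nu$ are bounded, so only a fixed finite set of $\gamma$ contributes to $\mathrm K_{F_\nu}(1,h)$. If $\gamma\notin H(\Q)$, then $\gamma x\ne x$ by \eqref{eq:H}, and Lemma \ref{lem:decay} bounds its contribution by $O(\beta(\nu)T^{-1/2})$. Unfolding the other terms, we get
\[
J(\nu)=\int_{H(\A_f)}F_\nu(h)\,dh+O\bigl(\beta(\nu)T^{-1/2}\bigr).
\]

Up to a positive constant, integration over $H(\Q_p)$ is the linear form on $\cH_p$ given by the diagonal matrix coefficient of $1_{H(\Q_p)K_p}\in L^2(H(\Q_p)\backslash G(\Q_p))$. By the spectral theorem, it is integration of the Satake transform against a non-zero finite positive measure $\sigma$, supported on a compact set of hermitian characters of $\cH_p$. Spherical inversion at the identity of $G(\R)$ now gives
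\[
\int_{H(\A_f)}F_\nu(h)\,dh=c_1\iint|\Psi(\mu,s)|^2\,|\hat k_\nu(\mu)|^2\,b(\mu)\,d\mu\,d\sigma(s)
\]
with a constant $c_1>0$. This is $\gg\beta(\nu)$ by Lemmas \ref{lem:k} and \ref{lem:Psi}.
\end{proof}

\subsection{The mean square}

\begin{theo}\label{thm:mean}
There is $Q>0$ such that for balanced $\nu$ with $T$ large,
\[
\sum_{\phi\in\cB_x(\nu,Q)}|\phi(x)|^2\gg\beta(\nu).
\]
\end{theo}

\begin{proof}
Applying \eqref{eq:bessel} at the finitely many points of the period, we find that
\[
\sum_{\phi\in\cB}|\hat f_\nu(\phi)|^2|\cP(\phi)|^2\ll\beta(\nu).
\]
The multiplier $\Psi$ is bounded on unitary parameters, so $\hat f_\nu(\phi)\ll|\hat k_\nu(\nu_\phi)|$. Hence \eqref{eq:rtf}, Proposition \ref{prop:geom} and the Cauchy--Schwarz inequality give
\[
\sum_{\cP(\phi)\ne0}|\hat k_\nu(\nu_\phi)|^2|\phi(x)|^2\gg\beta(\nu).
\]
Cover $\fa^*$ by unit balls centred at the points $\mu$ of a lattice. The sets $\cB(\mu,1+|\rho|)$ then cover $\cB$. By \eqref{eq:local}, \eqref{eq:beta} and the rapid decay of $\hat k_\nu$, the forms outside $\cB(\nu,Q)$ contribute $O(\beta(\nu)/Q)$, with a constant independent of $Q$. We fix $Q$ large and use $\hat k_\nu(\nu_\phi)\ll1$.
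\end{proof}

\section{The size of the distinguished spectrum}

From now on $x$ is special, $Q$ is fixed, and $\nu$ is balanced with $T$ large. We take $k_\nu$ from Lemma \ref{lem:k} for this $Q$.

\subsection{Satake parameters}

\begin{prop}\label{prop:satake}
There is a finite $W_0$-stable set $\Xi\subset(X_*\smallsetminus\{0\})\times\frac12\Z$, effectively computable from $(G_\C,H_\C)$, such that for every $p\in\sL$ the polynomial
\[
D_p(s)=\prod_{(\xi,e)\in\Xi}\bigl(s(\xi)-p^e\bigr)
\]
vanishes at $s_p(\phi)$ whenever $\phi\in\cB$ and $\cP(\phi)\ne0$.
\end{prop}

\begin{proof}
We first work over $\C$. Fix a maximal torus $\sT_H$ of $H_\C$ and embed the flag variety of $G_\C$ equivariantly in a projective space. The stabilizer in $\sT_H$ of a point is an intersection of kernels of differences of weights. So the tori $(\sT_H\cap B)^\circ$, with $B$ a Borel subgroup, belong to an explicit finite list. Choose a non-trivial cocharacter of each non-trivial torus in the list, and let $C_1$ bound the absolute values of their weights on $\fg$.

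A maximal torus of $B\cap H_\C$ is non-trivial by \eqref{eq:special}. After conjugation by $H(\C)$ it lies in $\sT_H$, and by maximality it then belongs to the list. It therefore has a non-trivial cocharacter whose weights on $\fg$ are bounded by $C_1$. Choosing an isomorphism $\overline\Q_p\cong\C$, we get the same statement over $\overline\Q_p$, with the same $C_1$.

Now suppose that $\cP(\phi)\ne0$. The $G(\Q_p)$-span of $\phi$ is an irreducible spherical representation, and $\cP$ is a non-zero $H(\Q_p)$-invariant form on it. This representation is a quotient of the principal series induced from an unramified character $\chi$ with parameter $s$ in the orbit $s_p(\phi)$. So we obtain a non-zero $H(\Q_p)$-invariant distribution on the corresponding line bundle over the $p$-adic flag variety.

For an algebraic action, a non-zero invariant distribution can exist only if some orbit carries one \cite[6.9 and 6.15]{BZ}. Since $H(\Q_p)$ is unimodular, there is thus a Borel $\Q_p$-subgroup $B$ such that, with $I=B\cap H$,
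\begin{equation}\label{eq:orbit}
\chi\delta_B^{1/2}(g)=\bigl|\det\bigl(\Ad(g)|_{\mathrm{Lie}\,I}\bigr)\bigr|_p\qquad(g\in I(\Q_p)).
\end{equation}
A maximal torus of $I$ defined over $\Q_p$ embeds in the torus quotient of $B$, so it is split. Evaluate \eqref{eq:orbit} at the image of $p$ under the cocharacter found above. We get $s(\xi)=p^e$, where $\xi\ne0$, $|\langle\alpha,\xi\rangle|\le C_1$ for all roots $\alpha$, $e\in\frac12\Z$ and $|e|\le2nC_1$. Let $\Xi$ be the set of all such pairs. It is finite because $G$ is semisimple.
\end{proof}

In the rest of this section $R$ is a parameter with $2\le R\le T^{1/2}$, and implied constants do not depend on it. The letter $C$ denotes exponents which may change from line to line. Each is computable from $\Xi$ and the absolute root datum of $G$.

\subsection{The contribution of the cusps}

\begin{prop}\label{prop:middle}
We have
\[
\sum_{\phi\in\cB(\nu,Q)}\int_{Y(R,T^{C_0})}|\phi|^2\ll\beta(\nu)\,R^{-1/2}(\log T)^n .
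\]
\end{prop}

\begin{proof}
For $y\in G(\A)$ put $z=y_\infty x$ and
\[
N(y,t)=\#\{\gamma\in G(\Q): y_f^{-1}\gamma y_f\in K_f,\ d(z,\gamma z)\le t\}.
\]
This depends only on the image of $y$ in $Y$. Let $t_0$ be a large constant. By \eqref{eq:bessel} and Lemma \ref{lem:decay}, for every $\epsilon>0$ we have
\begin{equation}\label{eq:N}
\sum_{\phi\in\cB(\nu,Q)}|\phi(y)|^2\ll\beta(\nu)\bigl(N(y,\epsilon)+(T\epsilon)^{-1/2}N(y,t_0)\bigr).
\end{equation}

For each $\alpha\in\Delta_0$ fix a non-zero rational root vector $Z_\alpha$, so divisible that $\exp Z_\alpha$ lies in $\omega_fK_f\omega_f^{-1}$ for all $\omega\in\Omega$. Let $y=a\omega$ with $\alpha(a)=|a|\ge R$, and put
\[
u_i=\exp\bigl(i\lfloor|a|/R\rfloor Z_\alpha\bigr)\in G(\Q)\qquad(i\in\Z,\ 0\le i<R).
\]
Then $y_\infty^{-1}u_iy_\infty=\exp(t_iZ)$ with $Z=\Ad(\omega_\infty^{-1})Z_\alpha$, where the $t_i\in[0,1]$ are spaced at least $1/(2R)$ apart. The element $Z$ lies in a fixed compact set of non-zero nilpotent elements. Since $\mathfrak k$ contains no such element and $K_\infty$ contains no non-trivial unipotent element, we have $d(x,\exp(tZ)x)\asymp|t|$ uniformly for $|t|\le1$.

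So for a small constant $c_2>0$, the points $u_iz$ are more than $2c_2/R$ apart and stay at bounded distance from $z$. If $\gamma$ is counted by $N(y,c_2/R)$, then $u_i\gamma z$ lies within $c_2/R$ of $u_iz$. The products $u_i\gamma$ are therefore distinct, and all are counted by $N(y,t_0)$. Thus $N(y,c_2/R)\le N(y,t_0)/R$. With $\epsilon=c_2/R$ and $R\le T^{1/2}$, the right side of \eqref{eq:N} is $\ll\beta(\nu)R^{-1/2}N(y,t_0)$.

It remains to integrate $N(y,t_0)$. It equals $\#\{\gamma:\gamma y\in yU\}$ for a fixed compact set $U\subset G(\A)$. The set of $a\omega$ with $|a|\le T^{C_0}$ is covered by $O((\log T)^n)$ translates $a_j\Omega'$ of a fixed compact set $\Omega'$. For $y\in a_j\Omega'$ we have
\[
N(y,t_0)\le\sum_{\gamma\in G(\Q)}1_{a_j\Omega'U}(\gamma y).
\]
The integral of the right side over $[G]$ is $\vol(\Omega'U)$, which finishes the proof.
\end{proof}

\subsection{Almost fixed points}

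Put $S_R=\{a\omega_\infty x: a\in A^+,\ |a|\le R,\ \omega\in\Omega\}\subset S$.

\begin{lem}\label{lem:tube}
There is an integer $m\ge4$, computable from $n$, with the following property. Let $\gamma\in G(\Q)$ be non-central, and suppose that the entries of $\Ad(\gamma)$ and their common denominator are $O(R^{C})$. Then, with a new exponent $C$,
\[
\int_{S_R}\bigl(1+T\,d(z,\gamma z)\bigr)^{-1/2}dz\ll R^CT^{-1/m}.
\]
\end{lem}

\begin{proof}
Let $\epsilon$ be the maximum of $d(z,\gamma z)$ on the unit ball about $x$. We first show that
\begin{equation}\label{eq:liouville}
\epsilon\gg R^{-C}.
\end{equation}
We may assume $\epsilon\le1$. Write $\gamma=\exp(X)k$ with $X\in\fp$ and $k\in K_\infty$. Then $|X|\le\epsilon$, so $k$ moves the points of the unit ball by $O(\epsilon)$. Hence $\Ad(k)-1$ is $O(\epsilon)$ on $\fp$. It follows that $\Ad(\gamma)-1$ is $O(\epsilon)$ on the non-zero ideal $\fp+[\fp,\fp]$.

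The complexification of this ideal contains a simple ideal $\fg_1$ of $\fg_\C$, defined over a number field $E$ of degree at most $n$. Since $G$ is $\Q$-almost simple, the Galois conjugates of $\fg_1$ span $\fg_\C$. As $\gamma$ is rational and non-central, it acts non-trivially on $\fg_1$. So for some vector $Z$ in a fixed $E$-basis of $\fg_1$, some coordinate of $(\Ad(\gamma)-1)Z$ is a non-zero element of $E$. Its size is $O(\epsilon)$, while its denominator and its conjugates are $O(R^C)$. Taking the norm to $\Q$ gives \eqref{eq:liouville}.

Next write $z=gx$ with $g=\exp(Z)a'$, where $Z\in\mathfrak n$ and $a'\in\exp\fa$. We use as coordinates $Z$ and the values $t_1,\dots,t_r>0$ at $a'$ of the simple restricted roots of $G(\R)$. On $S_R$ the matrices $\Ad(g)^{\pm1}$ are $O(R^C)$. Hence $S_R$ and the unit ball lie in a coordinate box $\mathcal D$ on which $Z$ and the $t_i^{\pm1}$ are $O(R^C)$. On $\mathcal D$ the Riemannian measure is at most $O(R^C)$ times Lebesgue measure.

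Using the Hilbert--Schmidt norm for the Cartan inner product, put
\[
q(z)=\|\Ad(g^{-1}\gamma g)\|^2-n .
\]
If $g^{-1}\gamma g\in K_\infty\exp(X)K_\infty$ with $X\in\fa$, then $|X|=d(z,\gamma z)$ and $q(z)=4\sum_{\alpha>0}m_\alpha\sinh^2\alpha(X)$. Thus $q(z)\gg d(z,\gamma z)^2$ everywhere, and $q(z)\ll d(z,\gamma z)^2$ when $d(z,\gamma z)\le1$. For suitable integers $l$ and $m\ge4$ depending only on $n$, the function $q_1=(t_1\cdots t_r)^lq$ is a polynomial of degree at most $m$ in the coordinates.

The Remez inequality of Brudnyi and Ganzburg \cite{BG} states that for a measurable subset $\mathcal E$ of the convex body $\mathcal D$, of positive Lebesgue measure $|\mathcal E|$,
\[
\sup_{\mathcal D}|q_1|\le\bigl(4\dim S\cdot|\mathcal D|/|\mathcal E|\bigr)^m\sup_{\mathcal E}|q_1|.
\]
Take $\mathcal E=\{z\in\mathcal D:d(z,\gamma z)\le T^{-1/2}\}$. The left side is $\gg R^{-C}$ by \eqref{eq:liouville}, and $\sup_{\mathcal E}|q_1|\ll R^CT^{-1}$. Therefore $|\mathcal E|\ll R^CT^{-1/m}$. Outside $\mathcal E$ the integrand is at most $T^{-1/4}$, and the lemma follows.
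\end{proof}

\subsection{The amplifier}

\begin{prop}\label{prop:low}
For $R$ large we have
\[
\sum_{\phi\in\cB_x(\nu,Q)}\int_{Y(1,R)}|\phi|^2\ll\beta(\nu)\Bigl(\frac{\log R}{R}+R^CT^{-1/m}\Bigr).
\]
\end{prop}

\begin{proof}
For $p\in\sL$ let $h_p\in\cH_p$ have $L^2$-norm one and Satake transform proportional to the non-zero polynomial $D_p$. Put
\[
e_p=1_{K_p}-h_p^**h_p .
\]
Then $e_p(1)=0$, and $\hat e_p(\phi)=1$ whenever $\cP(\phi)\ne0$, by Proposition \ref{prop:satake}. All the $D_p$ lie in one finite-dimensional space. By H2), the $L^4$ and $L^2$ norms for Plancherel measure are equivalent on this space, uniformly in $p$. Hence $\|e_p\|_2\ll1$.

Let $L\gg R/\log R$ be the number of primes $p\le R$ in $\sL$, and let $e$ be the sum of the corresponding $e_p$. Since $e_p(1)=0$, the functions $e_p$ have disjoint supports in $G(\A_f)$. So
\[
\|e^**e\|_\infty\le\|e\|_2^2\ll L .
\]
On the other hand $\hat e(\phi)=L$ for $\phi\in\cB_x(\nu,Q)$. We apply \eqref{eq:bessel} to $k_\nu\otimes e$ at $y=a\omega$ with $|a|\le R$. With $z=y_\infty x$, Lemma \ref{lem:decay} gives
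\begin{equation}\label{eq:amp}
L^2\sum_{\phi\in\cB_x(\nu,Q)}|\phi(y)|^2\ll L\,\beta(\nu)\sum_{\gamma\in\Gamma_R}\bigl(1+T\,d(z,\gamma z)\bigr)^{-1/2},
\end{equation}
where $\Gamma_R$ is the set of $\gamma\in G(\Q)$ which contribute to the kernel for some such $y$.

For $\gamma\in\Gamma_R$ the entries of $\Ad(\gamma)$ are $O(R^C)$. By H1), their common denominator divides a fixed multiple of $(pp')^\kappa$ for some primes $p,p'\le R$. In particular $\#\Gamma_R\ll R^C$, and Lemma \ref{lem:tube} applies to the non-central elements of $\Gamma_R$.

We now integrate \eqref{eq:amp}. The finitely many central elements contribute $O(L\beta(\nu))$, because $Y$ has finite volume. For the others we bound the integral over $Y(1,R)$ by the integral over the set of all $a\omega$ with $|a|\le R$. The finite part of $\Omega$ consists of finitely many cosets of $K_f$, so Lemma \ref{lem:tube} bounds their total contribution by $O(L\beta(\nu)R^CT^{-1/m})$. Dividing by $L^2$ gives the result.
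\end{proof}

\subsection{The count}

\begin{theo}\label{thm:count}
There is $\delta>0$, effectively computable from $(G_\C,H_\C)$, such that
\[
\#\cB_x(\nu,Q)\ll\beta(\nu)\,T^{-2\delta}.
\]
\end{theo}

\begin{proof}
Lemma \ref{lem:high} and Propositions \ref{prop:middle} and \ref{prop:low} give
\[
\#\cB_x(\nu,Q)\ll\beta(\nu)\Bigl(R^{-1/2}(\log T)^n+\frac{\log R}{R}+R^CT^{-1/m}\Bigr).
\]
Take $R=T^{1/(m(C+1))}$. The bound then holds with $\delta=1/(5m(C+1))$. The constant $C_0$ affects only the implied constant.
\end{proof}

\section{Large values}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $Q$ from Theorem \ref{thm:mean} and $\delta$ from Theorem \ref{thm:count}. For balanced $\nu$ with $T$ large, the set $\cB_x(\nu,Q)$ is finite and non-empty, and
\[
\max_{\phi\in\cB_x(\nu,Q)}|\phi(x)|^2\ \ge\ \frac{1}{\#\cB_x(\nu,Q)}\sum_{\phi\in\cB_x(\nu,Q)}|\phi(x)|^2\ \gg\ T^{2\delta}.\qedhere
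\]
\end{proof}

\appendix
\section{Existence of special points}

\subsection{Rational Cartan involutions}\label{par:cartan}

\begin{proof}[Proof of Theorem \ref{thm:cartan}]
The Dynkin diagram has no non-trivial automorphism. So $G'$ is an inner form of a split group $G_0$, given by a class in $H^1(F,G_0^{\mathrm{ad}})$. The centre of $G_0^{\mathrm{sc}}$ has order at most two. The obstruction to lifting this class to $G_0^{\mathrm{sc}}$ is therefore a quaternion algebra, possibly split.

Choose a totally imaginary quadratic extension $E/F$ which splits this algebra. We have $H^1(E,G_0^{\mathrm{sc}})=1$ by the theorem of Kneser, Harder and Chernousov \cite[Theorem 6.6]{PR}. Hence $G'$ is split over $E$.

We next use a classical construction of tori, for which see also \cite[Ch.~6]{PR}. The restriction of scalars of the flag variety of $G'_E$ is a rational $F$-variety, so its $F$-points are Zariski dense. There is thus a Borel $E$-subgroup $B$ opposite to its conjugate $\overline B$. The intersection $\sT=B\cap\overline B$ is a maximal $F$-torus, split over $E$. The non-trivial element of $\mathrm{Gal}(E/F)$ sends the positive roots to the negative ones. As the diagram has no automorphism, it acts on the characters of $\sT$ by $-1$.

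It follows that $\sT(F_v)$ is compact, and that every point of order at most two of the adjoint torus $\sT^{\mathrm{ad}}$ is $F$-rational. Choose a Cartan involution of $G'(F_v)$ whose fixed group contains $\sT(F_v)$. It is algebraic and trivial on $\sT$, so it is conjugation by an element $t\in\sT^{\mathrm{ad}}(\C)$ with $t^2=1$. It is therefore defined over $F$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:main}}\label{par:examples}

It suffices to find a connected $\Q$-subgroup $H'$ with $H'(\R)$ compact, such that $B\cap H'_\C$ contains a non-trivial torus for every Borel subgroup $B$. Indeed, $H'(\R)$ fixes some $x\in S$, and $H'\subset H_x$ because $H'(\Q)$ is Zariski dense in $H'$. The existence of $H'$ depends only on the isogeny class of $G$. We shall use the fact that for an involution $\theta$, every Borel subgroup contains a $\theta$-stable maximal torus \cite[\S2]{HW}.

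\emph{Case 1.} Let $\theta$ be the given involution and put $H'=(G^\theta)^\circ$. Then $H'(\R)$ is compact. Let $\sT\subset B$ be a $\theta$-stable maximal torus. If $\sT^\theta$ were finite, $\theta$ would act by $-1$ on a Cartan subalgebra of the complexification of the non-split factor. This is impossible: a toral subalgebra of the $(-1)$-eigenspace has dimension at most the real rank of that factor, which is less than its absolute rank. So $B\cap H'_\C$ contains a non-trivial torus.

\emph{Case 2.} Here $G$ is isogenous to $\Res_{F/\Q}G'$, where $F$ is totally real and $G'$ is absolutely almost simple of type $B$, $C$, $F_4$, $E_7$ or $E_8$. The group $G'$ is non-compact at exactly one real place $v$, and it is not split there. Theorem \ref{thm:cartan} reduces this case to the first.

\emph{Case 3.} Even dimensions fall under Case 2. Let the dimension be $N-1$, with $N\ge6$ even. By the classification of groups of type $D$ over number fields \cite[\S2.3]{PR}, the group $G$ is isogenous to $\Res_{F/\Q}G'$, where $F$ is totally real and $G'$ is the connected isometry group of a quadratic form, or of a skew-hermitian form over a quaternion algebra. It is $\SO(N-1,1)$ at one real place $v$ and compact at the others.

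Choose an orthogonal basis of the form. Removing one suitable basis vector leaves a subspace which is definite at $v$. Let $H'$ be the restriction of scalars of the connected isometry group of this subspace. Then $H'(\R)$ is compact. Over $\C$, each factor of $H'\subset G$ is of the form $\SO(V_1)\subset\SO(V_1\oplus V_2)$, with $\dim V_2\le2$.

Let $\iota$ be $1$ on $V_1$ and $-1$ on $V_2$. A Borel subgroup of $\SO(V_1\oplus V_2)$ contains a maximal torus $\sT$ normalized by $\iota$, and $\iota$ permutes its $N$ weight lines. Each pair of exchanged lines contributes one to $\dim V_2$, and so does each line on which $\iota$ acts by $-1$. Hence at least $N-4>0$ of the lines lie in $V_1$. If a weight line lies in $V_1$, then so does the opposite one, because $\iota$ preserves the form. The one-dimensional subtorus of $\sT$ which acts trivially on all the other weight lines is then contained in $\SO(V_1)$. \qed

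\end{document}
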